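\documentclass[12pt,centertags]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{a4}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\pa}{\partial}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\reg}{Reg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Hyperconcave ends and open immersions]{On the completion of hyperconcave ends and the open immersion problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
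We give a smooth counterexample to the open immersion problem in every dimension $n\geqslant2$. It is a complex structure on $\R^{2n}$ whose holomorphic functions separate points and give local coordinates, and which admits no locally biholomorphic map to a Stein space. The obstruction is carried by the singular points which appear when hyperconcave ends are filled in.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

This paper compares the following two properties.

\begin{defn}
A complex space $M$ has \emph{enough functions} if $\cO(M)$ separates the points of $M$ and gives a local embedding at each of them. A manifold $M$ is \emph{spread} over a complex space $Z$ if there is a locally biholomorphic map $M\to Z$. An injective map of this kind is an \emph{open immersion}.
\end{defn}

Open subsets of Stein spaces have enough functions, and the \emph{open immersion problem} asks whether the converse holds. Col\c{t}oiu and Joi\c{t}a \cite{CJ} found a singular counterexample. The case of manifolds has remained open, see the introduction of \cite{Pr}. It is trivial in dimension one, where every manifold without compact components is Stein.

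Two classical non-Stein manifolds with enough functions fail to settle the question. Grauert's threefold without envelope of holomorphy lies in a normal Stein space (\cite{Gr}, \cite[\S4]{Co}). Preda \cite{Pr}, answering a question of Col\c{t}oiu, has recently shown that the C{\oe}ur\'e-Loeb bundle \cite{CL} is also open in a Stein space. Such an embedding underlies the counterexample of Kusakabe and Ohsawa \cite{KO} to the singular Levi problem.

Our aim is to solve the smooth problem in all the remaining dimensions. There is a second necessary condition to keep in mind: by Cartan's Theorem A, the tangent bundle of a manifold spread over a Stein space is spanned by global holomorphic vector fields. Our example satisfies this condition too, and it is topologically trivial.

\begin{theorem}\label{main}
For each $n\geqslant2$ there is a smooth family $(J_\tau)_{0\leqslant\tau\leqslant1}$ of complex structures on $\R^{2n}$, with $J_0$ the standard one, such that for $\tau>0$ the manifold $\Omega=(\R^{2n},J_\tau)$ has the following properties.
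\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $\Omega$ has enough functions.
\item The holomorphic vector fields on $\Omega$ span every tangent space.
\item Each relatively compact open subset of $\Omega$ has an open immersion into an affine algebraic variety.
\item $\Omega$ is not spread over any Stein space. In particular, it is not biholomorphic to an open subset of a Stein space.
\end{enumerate}
\end{theorem}

The starting point is the work of Marinescu and Dinh \cite{MD}. Let $M$ be a manifold of dimension $n\geqslant2$. We call an open set $X\subset M$ a \emph{hyperconcave end of $M$} if it carries a smooth, proper, strictly plurisubharmonic function $\varphi:X\to(-\infty,a)$ whose sublevel sets $\{\varphi\leqslant d\}$, $d<a$, are closed in $M$. By \cite[Th.\,1.2]{MD} the hole of such an end can be filled in. This means that $X$ is the complement of a compact set $H$ in a normal Stein space $\widehat X$ with isolated singularities, and $\varphi$ tends to $-\infty$ at $H$. For $n\geqslant3$ this goes back to Rossi \cite{Ro} and Andreotti-Siu \cite{AS}. The completion $\widehat X$ is unique \cite[Cor.\,3.2]{AS}.

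A smooth manifold thus determines singular points which do not belong to it. We show that every Stein space over which it is spread has to contain a trace of them. Write $Q_m=\C^n/\mu_m$, where the group $\mu_m$ of $m$-th roots of unity acts by scalars. For $m\geqslant2$ the vertex of $Q_m$ is an isolated singular point. We say that a point is \emph{of type $m$} if its germ is isomorphic to this one.

\begin{theorem}\label{ends}
Let $M$ be a connected manifold of dimension $n\geqslant2$, and let $\widehat M$ be obtained by filling in a family of pairwise disjoint hyperconcave ends of $M$. Every locally biholomorphic map $\iota$ from $M$ to a connected normal Stein space $Z$ extends to a holomorphic map $\Phi:\widehat M\to Z$, which is injective if $\iota$ is.

Moreover, let $S$ be the set of singular points in the $\cO(\widehat M)$-hull of a compact set. Then $\Phi(S)$ is finite, and $S$ contains points of type $m$ for only finitely many $m$.
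\end{theorem}

We shall build a space with enough functions in which the hull of one real torus contains points of all types. The manifold $\Omega$ is a dense cell in it from which all holomorphic functions extend. It is therefore not pseudoconvex. If one gives up (ii), there is also a pseudoconvex counterexample.

\begin{proposition}\label{convex}
There is a connected complex surface $P$ with enough functions, which is an increasing union of smooth affine surfaces, such that no product of $P$ with a complex manifold is spread over a Stein space.
\end{proposition}

Both constructions borrow from Forn{\ae}ss \cite{Fo} the idea of an infinite sequence of affine modifications whose discs escape to infinity. The charts are glued as for Danielewski surfaces, cf.\,\cite{Fi}. The ends used in Theorem \ref{main} have explicit completions. Thus what its proof takes from \cite{MD} is the method of filling in and extending by Hartogs' theorem, while the $L^2$ estimates of that paper are needed only for Theorem \ref{ends} in dimension two.

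Theorem \ref{ends} is proved in \S\ref{s2}. In \S\ref{s3} we construct the space with infinitely many ends, and in \S\ref{s4} we deduce Theorem \ref{main}. Proposition \ref{convex} is the subject of \S\ref{s5}.

\section{Extension of unramified maps}\label{s2}

The plan is to extend a map across the holes, to check that it stays unramified around the new singular points, and to read off the type of these points from their images.

A connected manifold spread over a Stein space is mapped into the regular part of a single irreducible component, and the normalization of that component is Stein. So there is no loss in letting $Z$ denote, from now on, a connected normal Stein space of dimension $n\geqslant2$. In this section $N$ is any connected normal space of dimension $n$ with isolated singularities.

For a holomorphic map $\Phi:N\to Z$, let $R(\Phi)$ be the union of $\sing N$, of $\Phi^{-1}(\sing Z)$, and of the support of the sheaf of relative differentials of $\Phi$. This is an analytic subset of $N$. Its complement is the set of regular points at which $\Phi$ is locally biholomorphic.

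\begin{proposition}\label{obstruction}
Let $\Phi:N\to Z$ be holomorphic and let $K\subset N$ be compact. Let $S$ be a set of singular points of $N$ which lie in the $\cO(N)$-hull of $K$ and are isolated in $R(\Phi)$. Then $\Phi(S)$ is finite, and $S$ contains points of type $m$ for only finitely many $m$.
\end{proposition}

We first describe $\Phi$ near a single point. The statement is local on $N$.

\begin{lemma}\label{local}
Assume that a punctured neighbourhood of $p\in N$ does not meet $R(\Phi)$, and set $q=\Phi(p)$. There are arbitrarily small connected neighbourhoods $U$ of $p$ and $V$ of $q$ such that $\Phi:U\to V$ is finite and surjective, $U\cap\Phi^{-1}(q)=\{p\}$, and $U\sm\{p\}\to V\sm\{q\}$ is an unramified covering of manifolds. If $p$ is singular, then $q$ is an isolated singular point of $Z$.
\end{lemma}

\begin{proof}
The fibre $\Phi^{-1}(q)$ has no component of positive dimension through $p$, since such a component would lie in $R(\Phi)$. Hence there are neighbourhoods $U$, $V$ such that $\Phi:U\to V$ is finite and $p$ is the only point of $U$ over $q$. This persists when we shrink $V$ and replace $U$ by its preimage in $U$, and these preimages form a neighbourhood basis of $p$. We may thus assume that $V$ is connected and that $U\sm\{p\}$ misses $R(\Phi)$.

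The image of a connected component of $U$ is an $n$-dimensional analytic subset of the irreducible space $V$, so it equals $V$. Every component therefore contains $p$, and $U$ is connected. By normality so is $U\sm\{p\}$. The map $U\sm\{p\}\to V\sm\{q\}$ is proper and locally biholomorphic, hence a covering, and $V\sm\{q\}$ is smooth.

If $q$ is a regular point, take for $V$ a ball. Since $n\geqslant2$, the punctured ball is simply connected and the covering has one sheet. A finite holomorphic bijection onto a normal space is biholomorphic, so $p$ is regular.
\end{proof}

\begin{proof}[Proof of Proposition \ref{obstruction}]
The set $\Phi(S)$ lies in the $\cO(Z)$-hull of $\Phi(K)$, which is compact. By Lemma \ref{local} it consists of zero-dimensional components of $\sing Z$. These form a locally finite family, so $\Phi(S)$ is finite.

Suppose that the types are unbounded. Then there are points $p_j\in S$, $j\geqslant1$, of types $m_j\to\infty$, with a common image $q$. Embed the germ $(Z,q)$ in some $(\C^\ell,0)$. Composing $\Phi$ with the quotient map at $p_j$, we get germs
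\[
\Psi_j:(\C^n,0)\longrightarrow(Z,q)\subset(\C^\ell,0)
\]
which are locally biholomorphic, as maps to $Z$, away from the origin. As $\Psi_j$ is invariant under $\mu_{m_j}$, it vanishes to order at least $m_j$ at $0$.

We now use a lifting argument familiar from the theory of quotient singularities \cite{Pri}. Fix $j$, and let $\Psi_j:U\sm\{0\}\to V\sm\{q\}$ be the covering given by Lemma \ref{local}. Choose a ball $B$ about $0$ with $\Psi_1(B\sm\{0\})\subset V\sm\{q\}$. Since $B\sm\{0\}$ is simply connected, there is a holomorphic map $\lambda:B\sm\{0\}\to U\sm\{0\}$ with $\Psi_1=\Psi_j\circ\lambda$. The map $\Psi_j:U\to V$ is proper and only $0$ lies over $q$, so $\lambda$ tends to $0$ at the origin and extends holomorphically. Hence $\Psi_1$ vanishes to order at least $m_j$. This holds for every $j$, so $\Psi_1$ is constant, which is absurd.
\end{proof}

\begin{lemma}\label{maps}
Let $M$ be a nonempty open subset of $\reg N$ such that the restriction $\cO(N)\to\cO(M)$ is onto. Then every locally biholomorphic map $\iota:M\to Z$ extends holomorphically to $N$.
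\end{lemma}

\begin{proof}
By Narasimhan's theorem \cite{Na} there is a proper injective holomorphic map $e:Z\to\C^{2n+1}$. Its image $Z'$ is analytic and $e:Z\to Z'$ is the normalization. The map $e\circ\iota$ extends to $N$, with values in $Z'$ by the identity theorem. The extension does not map $N$ into $\sing Z'$. As $N$ is normal and connected, it lifts to $Z$. The lift extends $\iota$ because $e$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ends}]
Let $X$ be one of the ends and $H=\widehat X\sm X$ its hole. The sets $H\cup\{\varphi<d\}$ are neighbourhoods of $H$. Since the ends are disjoint and the sets $\{\varphi\leqslant d\}$ are closed in $M$, the glued space $\widehat M$ is Hausdorff.

Extended by $-\infty$, the function $\varphi$ is plurisubharmonic on $\widehat X$. So $H$ is a compact pluripolar set. It is nowhere dense and disconnects no component of $\widehat X$. Hartogs' theorem holds on a connected normal Stein space of dimension at least two, for compact sets with connected complement (see e.g.\,\cite{MP}). Therefore $\cO(\widehat M)=\cO(M)$, and Lemma \ref{maps} provides $\Phi$.

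The set $R(\Phi)\cap\widehat X$ is contained in $H$. It is a compact analytic subset of a Stein space, hence finite. Thus $R(\Phi)$ is discrete, and the assertions on $S$ follow from Proposition \ref{obstruction}.

By Lemma \ref{local} the map $\Phi$ is open. Suppose that two distinct points have the same image, and let $U$, $U'$ be disjoint neighbourhoods of them. The open sets $\iota(U\cap M)$ and $\iota(U'\cap M)$ both have dense trace on the nonempty open set $\Phi(U)\cap\Phi(U')$. So they meet, and $\iota$ is not injective.
\end{proof}

\section{A space with infinitely many ends}\label{s3}

The discs $x\mapsto(x^{k+1},x^k)$, $\abs{x}\leqslant1$, all have their boundaries on the same torus of $\C^2$. We shall separate their centres and place a vertex of type $k+1$ at the centre of the $k$-th one. The work consists in showing that enough functions survive.

Let $Y_0=\C^n$, with coordinates $(w,\eta,y)\in\C\times\C\times\C^{n-2}$. Put
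\[
z=1+w\eta,\qquad E_0=\{w=0\},\qquad T=\{wz\neq0\}.
\]
Then $(w,z,y)$ are global coordinates on $Y_0\sm E_0$, and $T=(\C^*)^2\times\C^{n-2}$.

For $k\geqslant1$ let $\pi_k:\C^n\to Q_{k+1}$ be the quotient map. We write the points of $\C^n$ as $(s,t)$, with $t=(t_1,t')\in\C\times\C^{n-2}$. The invariant polynomials
\begin{equation}\label{chart}
x=s^{k+1},\quad u=1+s^kt_1,\quad y=s^kt',\quad w=x^{k+1}u,\quad z=x^ku
\end{equation}
are functions on $Q_{k+1}$. Set
\[
Y_k=\{u\neq0\}\subset Q_{k+1},\qquad E_k=\pi_k(\{s=0\}),\qquad p_k=\pi_k(0).
\]
The variety $Y_k$ is affine and contains $E_k$. On $Q_{k+1}\sm E_k$ the functions $(x,t/s)$ are global coordinates, and
\[
x=w/z,\qquad u=z^{k+1}/w^k,\qquad t/s=(u-1,y)/x
\]
on $Y_k\sm E_k$. So $(w,z,y)$ maps $Y_k\sm E_k$ isomorphically onto $T$.

Let $N$ be the result of gluing all the $Y_k$, $k\geqslant0$, along $T$. The functions $w,z,y$ are defined on all of $N$. The set $\{w=0\}$ is the disjoint union of the $E_k$, and $\{w\neq0\}=Y_0\sm E_0$.

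\begin{proposition}\label{space}
$N$ is a connected normal complex space whose singular points are the $p_k$, and $p_k$ is of type $k+1$. Furthermore:
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item $N$ has enough functions,
\item the holomorphic vector fields on $\reg N$ span its tangent bundle,
\item each $V_j=Y_0\cup\dots\cup Y_j$ is an affine variety, and
\item all the $p_k$ lie in the $\cO(N)$-hull of $K=\{\abs{w}=\abs{z}=1,\ y=0\}\subset T$.
\end{enumerate}
\end{proposition}

The proof rests on an algebraic substitute for a partition of unity. We regard the coordinate rings $\C[Y_k]$ as subrings of $\C[T]=\C[w^{\pm1},z^{\pm1},y]$. Their intersection $\cA$ contains $\C[w,z,y]$.

\begin{lemma}\label{unity}
For each $k\geqslant0$ there is $h_k\in\cA$ such that $h_k=1$ on $E_k$ and $h_k/(wz)\in\C[Y_j]$ for all $j\neq k$.
\end{lemma}

\begin{proof}
Assume that $h_0,\dots,h_{k-1}$ are known, and put $g_k=1-h_0-\dots-h_{k-1}$, with $g_0=1$. This element of $\cA$ vanishes on $E_j$ for $j<k$ and equals $1$ on $E_j$ for $j\geqslant k$. We set
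\[
v=z^{k+1}/w^k,\qquad h_k=g_k^{\,a}\,v^{2k+3},
\]
where the integer $a$ will be large. By \eqref{chart}, on $Y_j$ with $j\geqslant1$ we have
\[
v=x^{j-k}u,\qquad wz=x^{2j+1}u^2 .
\]

On $Y_k$ the function $v$ equals $u$ if $k\geqslant1$ and $z$ if $k=0$. So $h_k$ is regular there, and $h_k=1$ on $E_k$.

If $j>k$, then $(2k+3)(j-k)\geqslant2j+1$. Hence $v^{2k+3}/(wz)$ is regular on $Y_j$.

If $j<k$, then $v^{2k+3}/(wz)$ is regular on $Y_j\sm E_j$; for $j=0$ this is because its denominator is a power of $w$. Since $g_k$ vanishes on $E_j$, the product with a high power of $g_k$ is regular on $Y_j$. There are finitely many such $j$, so one exponent $a$ serves for all.
\end{proof}

If $f\in\C[T]$, then $(wz)^bf\in\C[w,z,y]$ for large $b$. For such $b$ the lemma gives
\begin{equation}\label{clear}
h_k^{\,b}f\in\C[Y_j]\qquad\text{for all }j\neq k .
\end{equation}

\begin{proof}[Proof of Proposition \ref{space}]
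(a) The functions $w,z,y$ are global coordinates on $\{w\neq0\}$, and $w$ separates this set from the $E_k$. The function $h_k$ separates $E_k$ from the other $E_j$. Let $f_1,\dots,f_r$ generate $\C[Y_k]$. By \eqref{clear}, the functions $F_i=h_k^{\,b}f_i$ belong to $\cA$ for large $b$. They agree with the $f_i$ on $E_k$, so they separate its points. Near $E_k$ we have $f_i=F_i/h_k^{\,b}$, so $(h_k,F_1,\dots,F_r)$ is a local embedding at each point of $E_k$.

In particular continuous functions separate the points of $N$, and $N$ is Hausdorff. The first sentence of the proposition is now clear from the charts.

(b) We claim that the $n$ vector fields
\begin{equation}\label{fields}
w^2\pa_w,\qquad w^2\pa_z,\qquad w^2\pa_{y_i}
\end{equation}
on $T$ extend holomorphically to $\reg N$. On $Y_0$ this follows from $\eta=(z-1)/w$. On $Y_k$, $k\geqslant1$, we pass to the coordinates $(x,u,y)$ of $T$, in which
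\[
w\pa_w=x\pa_x-ku\pa_u,\qquad z\pa_z=-x\pa_x+(k+1)u\pa_u .
\]
In terms of $(s,t)$,
\[
x\pa_x=\frac1{k+1}\Big(s\pa_s-k\sum t_i\pa_{t_i}\Big),\qquad
x\pa_u=s\pa_{t_1},\qquad x\pa_{y_i}=s\pa_{t_{i+1}} .
\]
Thus $xw\pa_w$, $xz\pa_z$ and $x\pa_{y_i}$ are holomorphic on $\reg Y_k$. Since $w=xz$, the claim follows.

The fields \eqref{fields} span the tangent space wherever $w\neq0$. At a regular point of $E_k$ the tangent space is spanned by algebraic vector fields $\xi$ on $\reg Y_k$: take the constant fields if $k=0$, and the images of the linear fields of $\C^n$ if $k\geqslant1$. Each $\xi$ is a combination of the fields \eqref{fields} with coefficients in $\C[T]$. By \eqref{clear}, $h_k^{\,b}\xi$ is holomorphic on $\reg N$ for large $b$, and it equals $\xi$ along $E_k$.

(c) A scheme is affine if finitely many global functions generate the unit ideal and the non-vanishing locus of each of them is affine \cite[Ex.\,II.2.17]{Har}. On $V_j$ we have $h_0+\dots+h_j+g_{j+1}=1$. The locus $\{h_i\neq0\}$ is a principal open subset of $Y_i$. The locus $\{g_{j+1}\neq0\}\cap V_j$ is a principal open subset of $Y_0$.

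(d) Define a holomorphic map $\delta_k:\C\to Y_k$ by $\delta_k(s^{k+1})=\pi_k(s,0)$. Then $\delta_k(0)=p_k$, while for $x\neq0$ the point $\delta_k(x)$ has coordinates $(w,z,y)=(x^{k+1},x^k,0)$. So $\delta_k$ maps the unit circle into $K$, and the maximum principle gives $\abs{f(p_k)}\leqslant\max_K\abs{f}$ for $f\in\cO(N)$.
\end{proof}

This already answers the open immersion problem for manifolds.

\begin{corollary}\label{first}
The manifold $\reg N$ has enough functions and is not spread over any Stein space.
\end{corollary}

\begin{proof}
Put $\sigma=\abs{s}^2+\abs{t}^2$. The images under $\pi_k$ of sufficiently small punctured balls are pairwise disjoint hyperconcave ends of $\reg N$, with $\varphi=\sigma+\log\sigma$. Filling them in gives $N$. We conclude by Theorem \ref{ends} and Proposition \ref{space}\,(a),\,(d).
\end{proof}

\section{Deformation of the affine space}\label{s4}

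Removing the hypersurfaces $E_k$, $k\geqslant1$, from $N$ leaves $Y_0=\C^n$. We shall bend each of them slightly before removing it. This does not change the diffeomorphism type of the complement, but it forces holomorphic functions to extend to all of $N$.

Fix a smooth function $\chi$ on $\R$ with compact support in $(-1/2,1/2)$ and $\chi(0)=1$. Put
\[
\beta(t)=\sum_{i=1}^{n-1}\chi(\abs{t}-i)\,t_i,\qquad t\in\C^{n-1}.
\]
The terms have disjoint supports, contained in $\{1/2<\abs{t}<n\}$, and $\beta(\zeta t)=\zeta\beta(t)$ for $\abs{\zeta}=1$. Part (a) of the next lemma is a case of Hartogs' theorem on singular graphs \cite{Ha}; we include the proof.

\begin{lemma}\label{graph}
Let $r$ be a positive continuous function on $[0,\infty)$ and $U=\{\abs{s}<r(\abs{t})\}\subset\C^n$. Let $c\neq0$ be such that $G=\{s=c\beta(t)\}$ lies in $U$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
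\item Every holomorphic function on $U\sm G$ extends to $U$.
\item An analytic subset of $U$ contained in $G$ has no irreducible component of positive dimension through the origin.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Expand $f\in\cO(U\sm G)$ in a Laurent series,
\[
f(s,t)=\sum_{j\in\mathbb Z}a_j(t)s^j,\qquad \abs{c\beta(t)}<\abs{s}<r(\abs{t}).
\]
Locally in $t$ the coefficients are Cauchy integrals over a fixed circle, so they are entire. For the same reason the plurisubharmonic functions $\psi_j=j^{-1}\log\abs{a_{-j}}$, $j\geqslant1$, are locally uniformly bounded above. On $\{\abs{t}<1/2\}$ the circle may be taken arbitrarily small, so $\psi_j\to-\infty$ there. Hence no subsequence converges in $L^1_{\mathrm{loc}}$, and by \cite[Th.\,4.1.9]{Ho} we have $\psi_j\to-\infty$ locally uniformly on $\C^{n-1}$.

It follows that $f^-=\sum_{j<0}a_js^j$ converges for all $s\neq0$. The series $f^+=\sum_{j\geqslant0}a_js^j$ converges on $U$. Fix $t$ with $\beta(t)\neq0$. By the identity theorem, $f^-=f-f^+$ on the disc $\abs{s}<r(\abs{t})$ minus the two points $0$ and $c\beta(t)$. The right side is holomorphic at $s=0$, so $a_j(t)=0$ for all $j<0$. Such $t$ fill a nonempty open set. Therefore $f^-=0$, and $f^+$ is the required extension.

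(b) Let $A$ be such a component. Since $\beta=0$ near the origin, $s$ vanishes on an open part of $A$, and hence on $A$. So $\beta=0$ on $A$. As $G$ is closed in $\C^n$, so is $A$, and $A$ is unbounded by the maximum principle. Being connected, it meets each sphere $\{\abs{t}=i\}$, $1\leqslant i\leqslant n-1$. Near a point of this sphere the equation $\beta=0$ means $t_i=0$. Thus every $t_i$ vanishes on $A$, and $A$ is a point, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $k\geqslant1$ consider the open subset
\[
W_k=\big\{\abs{w}<1/k,\ \ \abs{h_k}>1/2,\ \ \abs{h_j}<1/2\text{ for }0\leqslant j<k\big\}
\]
of $N$. We have $E_k\subset W_k\subset Y_k$, and the $W_k$ are pairwise disjoint. They form a locally finite family. This is clear where $w\neq0$, and the neighbourhood $\{\abs{h_j}>1/2\}$ of $E_j$ misses $W_k$ for $k>j$.

Choose a positive continuous function $r_k$ with
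\[
U_k=\{\abs{s}<r_k(\abs{t})\}\subset\pi_k^{-1}(W_k).
\]
Let $\rho_k$ be a smooth function on $[0,\infty)$, equal to $1$ near $0$ and with compact support in $[0,\min_{[0,n]}r_k)$. Pick $\varepsilon_k>0$ so small that the differential of $\varepsilon_k\rho_k(\abs{s})\beta(t)$ has norm at most $1/2$. For $0\leqslant\tau\leqslant1$ the map
\[
(s,t)\longmapsto\big(s+\tau\varepsilon_k\rho_k(\abs{s})\beta(t),\,t\big)
\]
is then a diffeomorphism of $\C^n$. It commutes with $\mu_{k+1}$ and is the identity outside a compact subset of $U_k\sm\{0\}$. It sends $\{s=0\}$ onto the graph $G_k=\{s=\tau\varepsilon_k\beta(t)\}$, which therefore lies in $U_k$.

Together, these maps induce a homeomorphism $\theta_\tau$ of $N$. Its restriction to $\reg N$ is a diffeomorphism which depends smoothly on $\tau$. Let $J_\tau$ be the pull-back of the complex structure of $\reg N$ to $Y_0=\R^{2n}$ by $\theta_\tau$. Then $J_0$ is standard, and $(\R^{2n},J_\tau)$ is biholomorphic to
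\[
\Omega=\theta_\tau(Y_0)=N\sm\bigcup_{k\geqslant1}\pi_k(G_k).
\]
Assertions (i), (ii) and (iii) follow from parts (a), (b) and (c) of Proposition \ref{space}.

We turn to (iv). Let $\tau>0$ and $f\in\cO(\Omega)$. Since the $W_k$ are disjoint, $f\circ\pi_k$ is defined on all of $U_k\sm G_k$. By Lemma \ref{graph}\,(a) it extends to $U_k$. The extension is invariant under $\mu_{k+1}$, so it descends to $\pi_k(U_k)$. This shows that $\cO(\Omega)=\cO(N)$.

Suppose that $\iota:\Omega\to Z$ is locally biholomorphic, with $Z$ as in \S\ref{s2}. Lemma \ref{maps} extends it to $\Phi:N\to Z$. The analytic set $R(\Phi)$ does not meet $\Omega$, so $U_k\cap\pi_k^{-1}(R(\Phi))\subset G_k$. By Lemma \ref{graph}\,(b), each $p_k$ is isolated in $R(\Phi)$. But the $p_k$ lie in the hull of $K$ and have types $k+1$. This contradicts Proposition \ref{obstruction}.
\end{proof}

\begin{remark}
In view of (iii), the obstruction cannot be seen on any compact part of $\Omega$. We do not know whether a \emph{relatively compact} open subset of a manifold with enough functions always has an open immersion into a Stein space.
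\end{remark}

\section{A pseudoconvex example}\label{s5}

We conclude with a variant of \S\ref{s3} in which all the charts are smooth and the discs converge to a curve. Here the obstruction comes from the vector fields.

\begin{proof}[Proof of Proposition \ref{convex}]
For $k\geqslant0$ let $P_k$ be a copy of $\C^2$ with coordinates $(w,\eta_k)$, and let $L_k=\{w=0\}\subset P_k$. We identify $P_k\sm L_k$ with $\C^*\times\C$, with coordinates $(w,z)$, by
\[
z=w^k(1+w\eta_k).
\]
Let $P$ be the union of the $P_k$, glued along $\C^*\times\C$. Define inductively
\[
g_k=1-h_0-\dots-h_{k-1},\qquad h_k=g_k^{\,k+1}z/w^k .
\]
On $P_j$ we have $z/w^k=w^{j-k}(1+w\eta_j)$. By induction, $g_k$ is divisible by $w$ on $P_j$ for $j<k$ and equals $1$ on $L_j$ for $j\geqslant k$. Hence $h_k$ is regular on $P$, equals $1$ on $L_k$, and is divisible by $w$ on every other $P_j$.

Since $w^{k+1}\eta_k=z-w^k$, the function $h_k^{\,k+1}\eta_k$ is regular on $P$ as well. The arguments for Proposition \ref{space}\,(a),\,(c) now apply word for word. They show that $P$ is a manifold with enough functions and that each $P_0\cup\dots\cup P_j$ is affine.

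Let $\xi_1,\xi_2$ be holomorphic vector fields on $P$ and set $f=(dw\wedge dz)(\xi_1,\xi_2)$. On $P_k$ we have $dw\wedge dz=w^{k+1}dw\wedge d\eta_k$. So the restriction $w\mapsto f(w,w^k)$ of $f$ to the line $\{\eta_k=0\}$ is entire and vanishes to order at least $k+1$ at $0$. Let $C$ be the maximum of $\abs{f}$ on $\{\abs{w}=\abs{z}=1\}$. The Schwarz lemma gives
\[
\abs{f(w,w^k)}\leqslant C\abs{w}^{k+1},\qquad 0<\abs{w}<1 .
\]
Letting $k\to\infty$ we obtain $f(w,0)=0$. Thus the holomorphic vector fields on $P$ do not span the tangent space at the point $(w,z)=(1/2,0)$.

If a product $P\times M$ were spread over a Stein space, its tangent bundle would be spanned by global vector fields, by Theorem A. Restricting them to a slice $P\times\{a\}$ and projecting to the first factor, we would get the same for $P$. This is impossible.
\end{proof}

\end{document}
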